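\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{cleveref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\title{Specialization and isolated points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an elementary obstruction to retract rationality: a point on the special fiber of a degeneration, defined over a function field, through which there is no rational curve. We use it to show that on every projective variety of dimension at least $13$, in every characteristic, a very general section of degree $d\geqslant 4$ is not retract rational. For $d\geqslant 5$, dimension at least $5$ suffices. We also solve the rationality problem for very general hypersurfaces of bidegree $(d,2)$ in $\P^a\times\P^b$, with $d\geqslant 3$ fixed and $b\geqslant a$, outside an asymptotically negligible range of $b$.
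\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Z$ be a proper scheme over a field $F$. We call a point $z\in Z(F)$ \emph{$R$-isolated} if every $F$-morphism $\varphi\colon\P^1_F\to Z$ with $\varphi(0)=z$ is constant. This means that $z$ is alone in its $R$-equivalence class, in the sense of Manin~\cite{manin}. A familiar example is the origin on the real plane cubic $x^2+y^2=x^3$.

A variety over an algebraically closed field $k$ may be covered by rational curves, and yet have $R$-isolated points over a function field $F/k$. This paper is based on the fact that one such point on a special fiber is enough to make the generic fiber irrational.

\begin{thm}\label{thm.criterion}
Let $k$ be an algebraically closed field and $\mc X$ a proper scheme over $k[\![\eps]\!]$, with special fiber $X_0$ and geometrically integral generic fiber $X$. Suppose that there exist a field extension $F/k$ and a point $\sigma\in\mc X(F[\![\eps]\!])$ such that
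\begin{enumerate}
\item[(i)] $\sigma$ is a smooth point of $X$ over $F(\!(\eps)\!)$, and
\item[(ii)] the reduction $\beta\in X_0(F)$ of $\sigma$ is $R$-isolated in $(X_0)_F$ and does not lie in $X_0(k)$.
\end{enumerate}
Then $X$ is not retract rational over the algebraic closure of $k(\!(\eps)\!)$.
\end{thm}

Rational and stably rational varieties are retract rational, so they are ruled out as well. Nothing is assumed about the characteristic of $k$, or about $X_0$ away from the point $\beta$ and the rational curves through it. We will take $\beta$ to be the generic point of a subvariety $B\subset X_0$ which is not uniruled, and along which $X_0$ has an anisotropic quadric as its tangent cone. This yields our main result.

\begin{thm}\label{thm.main}
Let $k$ be an uncountable algebraically closed field of any characteristic, $Y$ a projective $k$-variety of dimension $n+1$, and $H$ a very ample divisor on $Y$. Assume that
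\[
d\geqslant 5\ \text{ and }\ n\geqslant 4,\qquad\text{or}\qquad d=4\ \text{ and }\ n\geqslant 12 .
\]
Then a very general member of $|dH|$ is not retract rational.
\end{thm}

Our second application is to quadric bundles whose coefficients have small degree.

\begin{thm}\label{thm.quadrics}
Let $k$ be an uncountable algebraically closed field of any characteristic, let $a\geqslant 4$ and $d\geqslant 3$, and let $X\subset\P^a\times\P^b$ be a very general hypersurface of bidegree $(d,2)$.
\begin{enumerate}
\item[(a)] If $a\leqslant b<\sum_{i=0}^d\binom{a-1}{i}$, then $X$ is not retract rational.
\item[(b)] If $b\geqslant\binom{a+d}{d}$, then $X$ is rational.
\end{enumerate}
\end{thm}

Part (b) is elementary. We include it because, for fixed $d$, the two bounds on $b$ are both $a^d/d!+O(a^{d-1})$. Thus part (a) is asymptotically sharp.

\smallskip

We now compare these statements with earlier work. The specialization method of Voisin~\cite{voisin} and Colliot-Th\'el\`ene--Pirutka~\cite{ctp} obstructs the existence of a decomposition of the diagonal. It was applied to hypersurfaces in $\P^{n+1}$ by Totaro~\cite{totaro} and by Schreieder, who reached the degree $\log_2n+2$ in characteristic different from $2$ \cite{schreieder-slopes}, and a similar logarithmic bound in characteristic $2$ \cite{schreieder-torsion}. The dependence on $n$ was removed very recently. After Ottem's work on quartic sixfolds~\cite{ottem}, Hotchkiss~\cite{hotchkiss} treated all degrees $d\geqslant5$ in characteristic different from $2$, and B\"ohning, von Bothmer, Pirutka and Zhang~\cite{bbpz} treated quartics. For quadric bundles, see~\cite{hpt,schreieder-quadrics,luders-fiammengo}.

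In particular, \Cref{thm.main} is known when $Y=\P^{n+1}$ and the characteristic is not $2$, and in that case we only give a different proof. To our knowledge, the theorem is new for hypersurfaces in characteristic $2$ and for an arbitrary ambient variety $Y$, and the range in \Cref{thm.quadrics}(a) is new even over $\mathbb C$. In characteristic zero, one can often transport stable irrationality from one ambient variety to another by means of the motivic volume~\cite{nicaise-shinder,kontsevich-tschinkel,nicaise-ottem}. That technique rests on weak factorization, and it does not detect the failure of retract rationality.

The ingredients of our method are classical. The specialization of $R$-equivalence is due to Koll\'ar~\cite{kollar} and Madore~\cite{madore}, and we prove anisotropy by the valuation argument of Springer~\cite{springer}. The use of diagonal forms with independent monomial coefficients is familiar from~\cite{schreieder-quadrics,schreieder-slopes}. We pass from one geometric generic fiber to a very general fiber by Gabber's argument, as presented by Reichstein and Scavia~\cite{reichstein-scavia}. The difference from the usual specialization method is that we only deal with chains of rational curves, and not with rational equivalence of zero-cycles. As a result, no unramified class and no resolution of singularities is needed. For the difference between these two kinds of obstruction, see also~\cite{stably-connected}.

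The method has limits. It does not show that our varieties have no decomposition of the diagonal, and it misses quartics of small dimension. It also says nothing about cubic hypersurfaces; see \Cref{rem.cubics}.

\smallskip

The paper is organized as follows. \Cref{thm.criterion} is proved in \Cref{sect.specialization}. In \Cref{sect.cones} we convert it into a statement about linear systems. The subvariety $B$ is the same in all our applications, and we study it in \Cref{sect.B}. \Cref{thm.quadrics} follows quickly in \Cref{sect.quadrics}. In \Cref{sect.polynomials} we write down quartics and quintics which are singular along $B$, and in \Cref{sect.proof} we pull them back to $Y$.

\section{Notational conventions}

A \emph{variety} over a field $k$ is a geometrically integral separated $k$-scheme of finite type. A variety $X$ is \emph{retract rational} if there exist non-empty open subschemes $U\subset X$ and $V\subset\A^m$, and morphisms $i\colon U\to V$ and $\rho\colon V\to U$ with $\rho\circ i=\operatorname{id}_U$.

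If $B$ is a $k$-variety and $F=k(B)$, we view the generic point of $B$ as an element of $B(F)$. A statement holds for a \emph{very general} $k$-point of a variety $S$ if it holds outside a countable union of proper closed subsets of $S$. A quadratic form is \emph{anisotropic} if it has no non-trivial zero; this is the definition in characteristic $2$ as well. We write $\langle a_1,\dots,a_c\rangle$ for the form $\sum a_iz_i^2$.

The next lemma is the only case we need of the principle in~\cite{reichstein-scavia}.

\begin{lemma}\label{lem.very-general}
Let $k$ be an algebraically closed field.
\begin{enumerate}
\item[(a)] Let $k'/k$ be an algebraically closed extension. A $k$-variety $X$ is retract rational if and only if $X_{k'}$ is.
\item[(b)] Suppose that $k$ is uncountable. Let $\mc X\to S$ be a morphism of finite type to a $k$-variety $S$, whose geometric generic fiber is a variety which is not retract rational. Then a very general fiber is not retract rational.
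\end{enumerate}
\end{lemma}

\begin{proof}
(a) One implication is clear. For the other, spread out $U$, $V$, $i$ and $\rho$ over a finitely generated $k$-subalgebra of $k'$, and specialize at a general $k$-point.

(b) The family descends to a family $\mc X'\to S'$ over a countable algebraically closed subfield of $k$. By (a), the geometric generic fiber $X'$ of this family is not retract rational. As $S'$ is countable, a very general $s\in S(k)$ maps to the generic point of $S'$. For such $s$, the fiber $\mc X_s$ is a base change of $X'$, and we apply (a) again.
\end{proof}

\section{Specialization of rational curves}\label{sect.specialization}

We recall the proof of the following lemma from~\cite{kollar,madore}, since we will use it over imperfect residue fields.

\begin{lemma}\label{lem.chain}
Let $A$ be a discrete valuation ring with fraction field $L$ and residue field $F$. Let $\mc Z$ be a proper $A$-scheme and $\varphi\colon\P^1_L\to\mc Z_L$ an $L$-morphism. If the reduction of $\varphi(0)$ is $R$-isolated in $\mc Z_F$, then it is equal to the reduction of $\varphi(1)$.
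\end{lemma}

\begin{proof}
By properness, the rational map $\P^1_A\dashrightarrow\mc Z$ is defined outside finitely many closed points. Hence it extends to a morphism $W\to\mc Z$, where $W\to\P^1_A$ is a composition of blow-ups of closed points; see \cite[Tag 0AHI]{stacks}.

We claim that there are $F$-points $w_0,\dots,w_m$ of $W$, and closed subschemes $C_1,\dots,C_m$ of $W_F$ isomorphic to $\P^1_F$, such that $w_{j-1}$ and $w_j$ lie on $C_j$, and $w_0$, $w_m$ are the reductions of the sections $0$ and $1$. This is clear for $W=\P^1_A$. Suppose that it holds for $W$, and blow up a closed point $w$. The strict transform of each $C_j$ maps isomorphically to $C_j$. If $w$ is not one of the $w_j$, these strict transforms form a chain as required. If $w=w_j$, then $w$ is an $F$-point of a regular surface, so the exceptional curve is $\P^1_F$. The two curves or sections adjacent to $w_j$ in the chain now meet the exceptional curve in $F$-points, and we insert it between them. This proves the claim.

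The image of $w_0$ in $\mc Z_F$ is $R$-isolated. By induction on $j$, every $C_j$ is contracted to this point.
\end{proof}

\begin{proof}[Proof of \Cref{thm.criterion}]
Suppose that $X$ becomes retract rational over the algebraic closure of $K=k(\!(\eps)\!)$. The data $U,V,i,\rho$ are then defined over a finite extension of $K$. As $k$ is algebraically closed, this extension has the form $k(\!(\eps')\!)$. Our hypotheses are preserved by the base change $k[\![\eps]\!]\subset k[\![\eps']\!]$, so we may assume that the data are defined over $K$. Since $K$ is infinite, $V(K)$ is non-empty, and so there is a point $x\in U(K)$.

Let $L=F(\!(\eps)\!)$. The points of $X(L)$ which reduce to $\beta$ form an $\eps$-adic neighborhood of the smooth point $\sigma$. By the implicit function theorem, this neighborhood is Zariski dense in the variety $X_L$. We may therefore assume that $\sigma\in U(L)$.

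Compose the line $s\mapsto(1-s)\,i(\sigma)+s\,i(x)$ in $\A^m_L$ with $\rho$. Since $X$ is proper, we obtain a morphism $\varphi\colon\P^1_L\to X_L$ with $\varphi(0)=\sigma$ and $\varphi(1)=x$. By \Cref{lem.chain}, applied to $A=F[\![\eps]\!]$, the point $\beta$ is the reduction of $x$. This reduction lies in $X_0(k)$, contradicting (ii).
\end{proof}

\section{Anisotropic tangent cones}\label{sect.cones}

In this section $k$ is algebraically closed, $Y$ is a projective $k$-variety, and $B\subset Y$ is a closed subvariety whose generic point $\eta$ lies in the smooth locus of $Y$. We let $\m$ be the maximal ideal of $\mc O_{Y,\eta}$, set $F=k(B)$, and write $\beta\in B(F)$ for the generic point. We trivialize line bundles near $\eta$, so that their sections become elements of $\mc O_{Y,\eta}$.

\begin{defin}
If $f\in\m^2$, the \emph{tangent cone of $f$ along $B$} is the image of $f$ in $\m^2/\m^3$. It is a quadratic form on the $F$-vector space $(\m/\m^2)^\vee$.
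\end{defin}

\begin{lemma}\label{lem.confine}
Let $X_0\subset Y$ be the zero scheme of a section $f\in\m^2$ of a line bundle. Suppose that the tangent cone of $f$ along $B$ is anisotropic, and that $\beta$ is $R$-isolated in $B_F$. Then $\beta$ is $R$-isolated in $(X_0)_F$.
\end{lemma}

\begin{proof}
Let $\varphi\colon\P^1_F\to(X_0)_F$ satisfy $\varphi(0)=\beta$. It induces a local homomorphism $\varphi^*\colon\mc O_{Y,\eta}\to F[\![s]\!]$ which is the identity on residue fields. Choose a regular system of parameters $z_1,\dots,z_c$ of $\mc O_{Y,\eta}$, and write $f=\sum_{i\leqslant j}a_{ij}z_iz_j$.

Suppose that some $\varphi^*z_i$ is non-zero. Then $\varphi^*z_i=s^m\zeta_i$ for some $m\geqslant1$ and $\zeta_i\in F[\![s]\!]$, where the $\zeta_i(0)$ are not all zero. Dividing the equation $\varphi^*f=0$ by $s^{2m}$ and setting $s=0$, we find
\[
\sum_{i\leqslant j}a_{ij}(\beta)\,\zeta_i(0)\,\zeta_j(0)=0 .
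\]
This contradicts the anisotropy of the tangent cone. Thus $\varphi^*\m=0$, so $\varphi$ factors through $B_F$, and hence is constant.
\end{proof}

\begin{prop}\label{prop.system}
Let $\mc L$ be a very ample line bundle on $Y$. Assume that $\dim(B)\geqslant1$, and that
\begin{enumerate}
\item[(1)] $\beta$ is $R$-isolated in $B_F$,
\item[(2)] there is an $f\in H^0(Y,\mc L)$ which lies in $\m^2$ and has anisotropic tangent cone along $B$,
\item[(3)] there is a $g\in H^0(Y,\mc L)$ which lies in $\m\setminus\m^2$.
\end{enumerate}
Then the geometric generic member of $|\mc L|$ is not retract rational.
\end{prop}

\begin{proof}
Let $\phi_1,\dots,\phi_M$ be a basis of $H^0(Y,\mc L)$. The field $k(\!(\eps)\!)$ has infinite transcendence degree over $k$ \cite{maclane-schilling}, so we can choose $c_1,\dots,c_M\in k[\![\eps]\!]$ algebraically independent over $k(\eps)$. Set $h=\sum c_i\phi_i$, and let $\mc X\subset Y_{k[\![\eps]\!]}$ be given by
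\[
f+\eps g+\eps^3h=0 .
\]
The coordinates of this section in the basis $\phi_i$ are algebraically independent over $k$. Hence the generic fiber $X$ of $\mc X$ is a base change of the generic member of $|\mc L|$. By (3) we have $\dim(Y)>\dim(B)\geqslant1$, so $X$ is geometrically integral by Bertini's theorem \cite[Th\'eor\`eme 6.3]{jouanolou}.

We apply \Cref{thm.criterion} to $\mc X$. The special fiber is the zero scheme of $f$. The point $\beta$ is $R$-isolated on it by \Cref{lem.confine}, and is not a $k$-point because $\dim(B)\geqslant1$. It remains to lift $\beta$.

Since $k$ is perfect, the map $\m/\m^2\to\Omega_{Y/k}\otimes F$ is injective, so $dg$ does not vanish at the smooth point $\beta$ of $Y_F$. There is therefore an arc $\gamma\in Y(F[\![u]\!])$ with $\gamma(0)=\beta$ and $g(\gamma)=u$. Note that $f(\gamma)\in u^2F[\![u]\!]$. Consider the power series
\[
\Psi(\eps,u)=f(\gamma)+\eps u+\eps^3h(\gamma)\in F[\![\eps,u]\!].
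\]
The series $\eps^{-3}\Psi(\eps,\eps^2w)$ lies in $F[w][\![\eps]\!]$, and is congruent modulo $\eps$ to $w$ plus an element of $F$. By Hensel's lemma it has a root $w\in F[\![\eps]\!]$. Then $\sigma=\gamma(\eps^2w)$ is a point of $\mc X(F[\![\eps]\!])$ reducing to $\beta$. At $u=\eps^2w$ we have $\partial\Psi/\partial u\equiv\eps\pmod{\eps^2}$, so $\sigma$ is a smooth point of $X$.
\end{proof}

\section{A Calabi--Yau variety}\label{sect.B}

Let $k$ be an algebraically closed field and $r\geqslant3$. Choose $\lambda\in k$ with $\lambda^{r+1}\neq(r+1)^{r+1}$, and let $B_r\subset\mathbb G_m^{r+1}$ be defined by
\begin{equation}\label{e.B}
t_0t_1\cdots t_r=1,\qquad t_0+t_1+\dots+t_r=\lambda .
\end{equation}
This is a member of the well-known mirror family of Calabi--Yau hypersurfaces. Eliminating $t_0$, we may identify $B_r$ with the hypersurface in $\A^r$ given by
\begin{equation}\label{e.B2}
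Pt_r(S-t_r)=1,\quad\text{where } P=t_1\cdots t_{r-1},\ \ S=\lambda-t_1-\dots-t_{r-1}.
\end{equation}
As a polynomial in $1/t_r$, this equation is Eisenstein at the prime $t_1$. Thus $B_r$ is a variety of dimension $r-1$, and $t_1,\dots,t_{r-1}$ is a transcendence basis of its function field.

\begin{lemma}\label{lem.form}
The variety $B_r$ is smooth. It has a nowhere vanishing $(r-1)$-form $\omega$ such that, for every rational map $\Phi\colon W\dashrightarrow B_r$ from a smooth $k$-variety $W$, the form $\Phi^*\omega$ is regular on all of $W$.
\end{lemma}

\begin{proof}
On the torus $t_0\cdots t_r=1$ we have $\sum_l\dlog t_l=0$, and any $r$ of the forms $\dlog t_l$ are a basis of the cotangent bundle. For each $i$,
\[
d(t_0+\dots+t_r)=\sum_{l\neq i}(t_l-t_i)\dlog t_l .
\]
By the choice of $\lambda$, there is no point of $B_r$ with $t_0=\dots=t_r$. Hence $B_r$ is smooth, and we may define $\omega$ as the residue along $B_r$ of $\dlog t_1\wedge\dots\wedge\dlog t_r/(t_0+\dots+t_r-\lambda)$. On the open set where $t_i\neq t_j$ it is given by
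\begin{equation}\label{e.omega}
\omega=\pm\frac{1}{t_j-t_i}\bigwedge_{l\neq i,j}\dlog t_l .
\end{equation}

It suffices to prove that $\Phi^*\omega$ has no pole along a prime divisor $D\subset W$. Let $v$ be the valuation of $D$, and set $a_l=\Phi^*t_l$. Then $\sum v(a_l)=0$. If all the $v(a_l)$ vanish, then $\Phi$ is defined at the generic point of $D$, and there is nothing to prove. Otherwise, there are indices $i,j$ with $v(a_i)<0<v(a_j)$. Then $1/(a_j-a_i)$ vanishes along $D$, whereas a wedge product of forms $\dlog a_l$ has at most a simple pole. We conclude by \eqref{e.omega}.
\end{proof}

\begin{prop}\label{prop.isolated}
Let $B$ be a proper $k$-variety whose function field $F$ is a finite separable extension of $k(B_r)$. Then the generic point of $B$ is $R$-isolated in $B_F$.
\end{prop}

\begin{proof}
A morphism $\P^1_F\to B_F$ sending $0$ to the generic point gives a $k$-embedding $\psi\colon F\to F(s)$, such that $\psi(a)$ is regular at $s=0$ with value $a$, for every $a\in F$. We must show that $\psi(F)\subset F$. Since $F$ is algebraic over $k(B_r)$ and algebraically closed in $F(s)$, it is enough to show that $\psi(k(B_r))\subset F$.

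Suppose not. Then we may assume that $\partial_s\circ\psi$ is non-zero on $k(B_r)$. In characteristic zero this is automatic. In characteristic $p$, take the largest $e$ such that $\psi(k(B_r))\subset F(s^{p^e})$, and use $s^{p^e}$ as the new variable.

Let $U$ be a smooth variety with function field $F$. After shrinking $U$, the restriction of $\psi$ to $k(B_r)$ is a rational map $\Phi\colon\P^1\times U\dashrightarrow B_r$ which is defined along $\{0\}\times U$ and restricts to an \'etale morphism there. In particular, $\Phi^*\omega\neq0$. By \Cref{lem.form}, the form $\Phi^*\omega$ is regular on $\P^1\times U$. As $\P^1$ has no non-zero regular $1$-forms, the contraction of $\Phi^*\omega$ with $\partial_s$ is zero.

If $a_1,\dots,a_{r-1}$ is a separating transcendence basis of $k(B_r)$, then $\Phi^*\omega$ is a multiple of $d\psi(a_1)\wedge\dots\wedge d\psi(a_{r-1})$. Thus the $d\psi(a_i)$ are linearly independent, and the vanishing of the contraction means that $\partial_s\psi(a_i)=0$ for all $i$. Hence $\partial_s\circ\psi$ vanishes on $k(B_r)$, a contradiction.
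\end{proof}

We also need a supply of anisotropic forms over $k(B_r)$. Let
\[
\Lambda=k(\!(s_{r-1})\!)\cdots(\!(s_2)\!)(\!(s_1)\!),
\]
and let $v\colon\Lambda^*\to\Z^{r-1}$ be its standard valuation, so that $v(s_1),\dots,v(s_{r-1})$ is the standard basis. The valuation ring of $v$ is henselian, with residue field $k$. For $a\in\Lambda^*$, we call the image $[a]$ of $v(a)$ in $(\Z/2)^{r-1}$ the \emph{class} of $a$. We write $e_1,\dots,e_{r-1}$ for the standard basis of $(\Z/2)^{r-1}$.

\begin{lemma}\label{lem.classes}
\begin{enumerate}
\item[(a)] If $a_1,\dots,a_c\in\Lambda^*$ have pairwise distinct classes, then $\langle a_1,\dots,a_c\rangle$ is anisotropic over $\Lambda$.
\item[(b)] There is a $k$-embedding $k(B_r)\subset\Lambda$ such that
\[
[t_j]=e_j\quad(1\leqslant j\leqslant r-1),\qquad [t_r]=e_2+\dots+e_{r-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The non-zero terms of a sum $\sum a_iz_i^2$ have pairwise distinct valuations.

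(b) Put $t_1=1/s_1$, and $t_j=s_j$ for $2\leqslant j\leqslant r-1$. Then $v(S)=v(t_1)$. Substituting $t_r=\tau/(SP)$ turns \eqref{e.B2} into
\[
\tau-\frac{\tau^2}{S^2P}=1 .
\]
The element $1/(S^2P)$ is divisible by $s_1$, so by Hensel's lemma there is a solution $\tau\equiv1\pmod{s_1}$. For this solution $[t_r]=[S]+[P]=e_2+\dots+e_{r-1}$. The resulting $\Lambda$-point of $B_r$ is generic, because $t_1,\dots,t_{r-1}$ are algebraically independent.
\end{proof}

We fix this embedding from now on.

\section{Quadric bundles}\label{sect.quadrics}

\begin{proof}[Proof of \Cref{thm.quadrics}]
(a) Take $r=a$. On an affine chart of $Y=\P^a\times\P^b$, use coordinates $t_1,\dots,t_a$ on the first factor and $y_1,\dots,y_b$ on the second. Set $y_0=1$ and $t_0=\lambda-t_1-\dots-t_a$, and let
\[
z_0=1-t_0y_a,\qquad z_j=y_j-t_jy_{j-1}\quad(1\leqslant j\leqslant a).
\]
The $b+1$ equations $z_0=\dots=z_a=y_{a+1}=\dots=y_b=0$ define a subscheme isomorphic to $B_a$: they say that $y_j=t_1\cdots t_j$ for $j\leqslant a$, that the other $y_j$ vanish, and that \eqref{e.B} holds. Let $B$ be its closure in $Y$. It has codimension $b+1$, so these equations form a regular system of parameters at its generic point.

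Since $a\geqslant4$, the classes of $1,t_1,\dots,t_a$ are pairwise distinct, by \Cref{lem.classes}(b). Every vector of $(\Z/2)^{a-1}$ with at most $d$ non-zero entries is the class of a monomial of degree at most $d$ in $t_1,\dots,t_{a-1}$. By assumption, there are at least $b+1$ such vectors. We can therefore choose monomials $m_{a+1},\dots,m_b$ of degree at most $d$ such that
\[
1,\ t_1,\ \dots,\ t_a,\ m_{a+1},\ \dots,\ m_b
\]
have pairwise distinct classes. Let
\[
f=z_0^2+\sum_{j=1}^at_jz_j^2+\sum_{j=a+1}^bm_jy_j^2,\qquad g=z_0 .
\]
Both polynomials have degree at most $d$ in $t$ and at most $2$ in $y$, so they are sections of $\mc O(d,2)$. The tangent cone of $f$ along $B$ is $\langle1,t_1,\dots,t_a,m_{a+1},\dots,m_b\rangle$, which is anisotropic by \Cref{lem.classes}(a). In view of \Cref{prop.isolated}, all the hypotheses of \Cref{prop.system} hold. We conclude by \Cref{lem.very-general}(b).

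(b) Write the equation of $X$ as $\sum_\mu\mu\,q_\mu$, where $\mu$ runs over the $\binom{a+d}{d}$ monomials of degree $d$ on $\P^a$, and each $q_\mu$ is a quadratic form on $\P^b$. If $b\geqslant\binom{a+d}{d}$, the $q_\mu$ have a common zero. The generic fiber of $X\to\P^a$ is then a smooth quadric of positive dimension with a rational point, so $X$ is rational.
\end{proof}

\section{Quartics and quintics}\label{sect.polynomials}

In the last section, each quadratic equation $z_j$ of $B$ contributed a term $t_jz_j^2$, which has total degree $5$. To reach degree $4$, we will choose the equations so that consecutive ones have a variable in common. A linear multiple of each equation is then again a quadric, modulo the previous equation.

Throughout this section, $k_0\subsetneq k$ are algebraically closed fields, and $B_r$ and $\Lambda$ are formed over $k_0$. For a field extension $E/k_0$ we write $kE=\Frac(k\otimes_{k_0}E)$. We fix $\delta\in k\setminus k_0$.

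\begin{lemma}\label{lem.delta}
Let $q_0$ and $q_1$ be quadratic forms on $E^c$, with $q_0$ anisotropic. Then $q_0+\delta q_1$ is anisotropic over $kE$.
\end{lemma}

\begin{proof}
By Chevalley's extension theorem, the homomorphism $k_0[\delta]\to k_0$ sending $\delta$ to $0$ extends to a homomorphism $O\to k_0$, where $O$ is a valuation ring of $k$. Suppose that $\zeta$ is a non-trivial zero of $q_0+\delta q_1$. Clearing denominators, we may assume that its entries lie in $k\otimes_{k_0}E$. Expand them in a $k_0$-basis of $E$, and divide $\zeta$ by a coefficient of minimal valuation. Now the entries lie in $O\otimes_{k_0}E$, and their images in $E$ are not all zero. These images form a zero of $q_0$, a contradiction.
\end{proof}

\begin{prop}\label{prop.polynomial}
Assume that $d=5$ and $N\geqslant5$, or that $d=4$ and $N\geqslant13$. Then there exist $r\geqslant3$, a closed embedding $B_r\subset\A^N$ over $k_0$, and polynomials $f,g$ over $k$ of degree at most $d$, such that
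\begin{enumerate}
\item[(i)] $g$ vanishes to order exactly one along $B_r$,
\item[(ii)] $f$ vanishes to order two along $B_r$, and its tangent cone is anisotropic over $kE$ for every field $E$ with $k_0(B_r)\subset E\subset\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x_1,\dots,x_{2r-1}$ be variables. We abbreviate
\[
t_1=x_1,\qquad t_j=x_{2j-2}\quad(2\leqslant j\leqslant r),
\]
and we set $x_{2r}=\lambda-t_1-\dots-t_r$ and $x_{2r+1}=1$. Consider the $r$ quadrics
\begin{equation}\label{e.odd}
z_{2j-1}=x_{2j+1}-x_{2j-1}x_{2j}\qquad(1\leqslant j\leqslant r).
\end{equation}
The first $r-1$ of them say that $x_{2j-1}=t_1\cdots t_j$ for all $j\leqslant r$, and the last one then becomes \eqref{e.B2}. So these quadrics define a subscheme of $\A^{2r-1}$ isomorphic to $B_r$. In both cases below we take $g=z_1$.

\medskip
{\bf Case 1: $d=5$.} Write $N=2r-1+e$, with $r\geqslant3$ and $e\in\{0,1\}$. If $e=1$, add a variable $y$, and the equation $y=0$. Let
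\[
f=z_1^2+\sum_{j=2}^rt_{j-1}z_{2j-1}^2+t_1t_2y^2,
\]
omitting the last term if $e=0$. The tangent cone is $\langle1,t_1,\dots,t_{r-1}\rangle$, with the additional entry $t_1t_2$ if $e=1$. These entries have pairwise distinct classes. Now (ii) follows from \Cref{lem.classes}(a) and from \Cref{lem.delta} with $q_1=0$.

\medskip
{\bf Case 2: $d=4$.} Write $N=3r-2+e$, with $r\geqslant5$ and $e\in\{0,1,2\}$. Add variables $u_1,\dots,u_{r-1}$ and $y_1,\dots,y_e$. Define
\[
w_{2j-1}=x_{2j+1}\quad(1\leqslant j\leqslant r),\qquad w_{2j}=u_j\quad(1\leqslant j\leqslant r-1),
\]
and
\[
z_i=w_i-x_ix_{i+1}\qquad(1\leqslant i\leqslant 2r-1).
\]
For odd $i$ this agrees with \eqref{e.odd}, and for even $i$ the equation $z_i=0$ only expresses $u_{i/2}$ in terms of the other variables. Thus the $z_i$ and $y_l$ define $B_r\subset\A^N$, and they form a regular system of parameters at its generic point.

All the $x_i$ and $w_i$ have degree at most one. Hence the left side of the identity
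\begin{equation}\label{e.syzygy}
x_{i-1}w_i-x_{i+1}w_{i-1}=x_{i-1}z_i-x_{i+1}z_{i-1}\qquad(2\leqslant i\leqslant2r-1)
\end{equation}
has degree at most two, and
\[
f=z_1^2+\sum_{i=2}^{2r-1}\delta^{2i-2}\,z_i\,(x_{i-1}w_i-x_{i+1}w_{i-1})+\sum_{l=1}^et_1t_{l+2}\,y_l^2
\]
has degree at most four. Set $\zeta_i=\delta^{i-1}z_i$. By \eqref{e.syzygy} we have $f=q_0+\delta q_1$, where
\[
q_0=\zeta_1^2+\sum_{i=2}^{2r-1}x_{i-1}\zeta_i^2+\sum_{l=1}^et_1t_{l+2}\,y_l^2,\qquad
q_1=-\sum_{i=2}^{2r-1}x_{i+1}\zeta_{i-1}\zeta_i .
\]
The tangent cone of $f$ is obtained by evaluating the coefficients of $q_0$ and $q_1$ in $k_0(B_r)$. By Lemmas~\ref{lem.classes}(a) and~\ref{lem.delta}, it remains to check that the coefficients of $q_0$ have pairwise distinct classes.

On $B_r$, the functions $x_1,\dots,x_{2r-2}$ are the products $t_1\cdots t_j$ for $1\leqslant j\leqslant r-1$, together with $t_2,\dots,t_r$. The coefficients $1,t_2,\dots,t_r$ have the classes
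\[
0,\quad e_2,\quad\dots,\quad e_{r-1},\quad e_2+\dots+e_{r-1},
\]
none of which involves $e_1$. The remaining coefficients are the products $t_1\cdots t_j$ and at most two further elements, $t_1t_3$ and $t_1t_4$. Their classes are
\[
e_1+\dots+e_j\quad(1\leqslant j\leqslant r-1),\qquad e_1+e_3,\qquad e_1+e_4 .
\]
Since $r\geqslant5$, all of these classes are distinct.
\end{proof}

\begin{rmk}\label{rem.small}
Case 2 also works for $r=4$ and $e\in\{0,1\}$. Consequently, \Cref{thm.main} holds for $d=4$ and $n=9,10$ as well.
\end{rmk}

\section{Sections of an arbitrary projective variety}\label{sect.proof}

\begin{proof}[Proof of \Cref{thm.main}]
Let $N=n+1$. The pair $(Y,H)$ descends to a pair $(Y_0,H_0)$ over a countable algebraically closed subfield $k_0\subset k$. Note that $k_0\neq k$. Let $B_r\subset\A^N\subset\P^N$, $f$ and $g$ be given by \Cref{prop.polynomial}, in degree $4$ if $d=4$ and in degree $5$ otherwise. Homogenizing, we regard $f$ and $g$ as sections of $\mc O(d)$.

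Embed $Y_0$ by $|H_0|$ and choose a smooth point $y\in Y_0(k_0)$. Project from a linear subspace of codimension $N+1$ which is disjoint from $Y_0$ and from its projective tangent space at $y$. This gives a finite morphism $\pi\colon Y_0\to\P^N$ which is \'etale at $y$ and satisfies $\pi^*\mc O(1)=\mc O(H_0)$.

Let $O\subset\Lambda$ be the valuation ring of $v$. The embedding $k_0(B_r)\subset\Lambda$ is a $\Lambda$-point of $\P^N$, and it extends to a point $\xi\in\P^N(O)$. After composing $\pi$ with an automorphism of $\P^N$, we may assume that $\pi(y)$ is the reduction of $\xi$. Since $O$ is henselian and $\pi$ is \'etale at $y$, the point $\xi$ lifts to a point of $Y_0(O)$ with reduction $y$. Let $\eta\in Y_0$ be the image of the generic point of $\Spec(O)$ under this lift, and let $E$ be its residue field. Then $\pi$ is \'etale at $\eta$, the point $\pi(\eta)$ is the generic point of $B_r$, and
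\[
k_0(B_r)\subset E\subset\Lambda,
\]
where the first extension is finite and separable.

Let $B\subset Y$ be the base change to $k$ of the closure of $\eta$. It is a variety of dimension $r-1\geqslant2$, with function field $kE$, and $\pi$ is \'etale at its generic point. We check the hypotheses of \Cref{prop.system} for $B$ and $\mc L=\mc O(dH)$. Condition (1) is \Cref{prop.isolated}. An \'etale morphism preserves regular systems of parameters. Hence $\pi^*g$ satisfies (3), and the tangent cone of $\pi^*f$ along $B$ is obtained from the tangent cone of $f$ along $B_r$ by extending scalars to $kE$. It is anisotropic by \Cref{prop.polynomial}(ii), which gives (2).

Thus the geometric generic member of $|dH|$ is not retract rational. The theorem follows from \Cref{lem.very-general}(b).
\end{proof}

\begin{example}
Consider complete intersections of dimension $n\geqslant12$ and of a given multidegree in a projective variety, for instance a projective space or a Grassmannian. Suppose that one of the degrees is at least $4$. Then a very general such complete intersection is not retract rational, in any characteristic. To see this, apply the above argument with $Y$ equal to the geometric generic complete intersection of the remaining degrees, and then use \Cref{lem.very-general}(b).
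\end{example}

\begin{rmk}\label{rem.cubics}
\Cref{prop.system} never applies to cubic hypersurfaces in projective space. Indeed, let $X_0$ be a cubic which is singular along a subvariety $B$ of positive dimension. The line joining the generic point $\beta$ of $B$ to a $k$-point of $B$ is defined over $k(B)$. It passes through two singular points of $X_0$, so it is contained in $X_0$. Hence $\beta$ is not $R$-isolated. Whether a very general cubic of dimension at least $4$ is stably rational remains open.
\end{rmk}

\end{document}
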